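\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\proof}{\noindent{\bf Proof:} \ }
\newcommand{\stopproof}{\hfill$\blacksquare$\medskip}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theor}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{quest}{Question}[section]

\title{Trivial Isomorphisms of Ultraproducts of C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consistently, there is a nonprincipal ultrafilter on $\omega$ for which every isomorphism between ultraproducts of separable C*-algebras comes from representations whose Kadison--Kastler distance tends to zero. For this ultrafilter a separable nuclear C*-algebra is determined by its ultrapower. The model is obtained by adding $\aleph_2$ Cohen reals to $L$.
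\end{abstract}

\section{Introduction}

An isomorphism between norm ultraproducts $\prod_U A_n$ and $\prod_U B_n$ will be called {\em trivial} if $A_n$ and $B_n$ can be placed on common Hilbert spaces in such a way that it becomes the identity. Here, and throughout, $U$ is a nonprincipal ultrafilter on $\omega$ and $A_n$ and $B_n$ are separable C*-algebras. Under the Continuum Hypothesis such ultraproducts are saturated, so they are isomorphic as soon as they are elementarily equivalent. Even non-isomorphic AF algebras can then have the same ultrapower --- see \cite{farah}. When $U$ is replaced by the cofinite filter, forcing axioms impose rigidity \cite{mv.cor,vignati}. The proofs of this cut the index set into many large pieces, which an ultrafilter does not permit.

For discrete structures Shelah has constructed ultrafilters, in Cohen extensions, for which isomorphisms of ultraproducts act coordinatewise. Valuation rings are treated in \cite{vive2} and the canonical theory of the strong independence property, with $2^{\aleph_0}=\aleph_3$, in \cite{vive3}. Problem~1 of \cite{vive3} asks which pairs of countable models can be forced to have non-isomorphic ultrapowers. Among metric structures, De Bondt and Thom \cite{dbt} asked whether an ultraproduct of finite symmetric groups can have only inner automorphisms, and this is answered in the recent preprint \cite{sofic}.

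The aim here is to settle the rigidity problem for ultraproducts of C*-algebras. It will be shown to be consistent that, for some $U$, all isomorphisms are trivial. Nothing but separability is assumed of the algebras. For this $U$ the norm ultraproducts of matrix algebras have only inner automorphisms, and separable nuclear algebras with isomorphic ultrapowers are isomorphic. A complete answer to the version of Shelah's problem for separable C*-algebras also follows.

The plan is taken from the work of Shelah and Stepr\=ans \cite{shst} on $\mathcal P(\omega)/[\omega]^{<\aleph_0}$, which in turn builds on \cite{proper} and \cite{vel}. A map which is nowhere covered by countably many simple maps is destroyed by adding a real that can have no image. The obstruction survives later steps because a Cohen name has only countably many ground model approximations. A map which escapes destruction is then somewhere trivial and, as the main theorem of \cite{shst} warns, a separate argument is needed to make it trivial everywhere. The oracles of \cite{shst} are replaced here by promises to keep certain sequences indiscernible. The idea of building an ultrafilter alongside Cohen reals which realize large types is Shelah's \cite{second,vive2,vive3}, and the ideals used below are relatives of his bigness notions. On the side of operator algebras, the main point is that isomorphisms are made to preserve ultralimits of pure states. This confines the failure of triviality to a finite dimensional subspace, where it can be repaired.

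Some terminology is needed to make this exact. The phrase {\em almost all} always refers to $U$.

\begin{defin}
A subset of a product $\prod_n S_n$ is {\em internal} if it has the form $\{s: s_n\in C_n\mbox{ for almost all }n\}$. Countable intersections of internal sets are {\em $\Pi$-sets} and countable unions are {\em $\Sigma$-sets}. A map into a product, or into a metric ultraproduct, is {\em internal} if it is induced by maps on the coordinates. In particular, an internal real function has the form $s\mapsto\lim_U t_n(s_n)$ with the $t_n$ uniformly bounded.
\end{defin}

Weak inequalities between internal functions define $\Pi$-sets and strict ones define $\Sigma$-sets. The uniform distance between two internal maps is the limit along $U$ of the uniform distances between their coordinates. Since metric ultraproducts are complete, a uniform limit of internal maps is internal.

\begin{defin}
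Let $\bA=\prod_U A_n$ and $\bB=\prod_U B_n$. A $*$-isomorphism $\Theta:\bA\to\bB$ has {\em product form} if its restriction to the unit ball is internal. It is {\em trivial} if, for almost all $n$, there are faithful representations $\pi_n$ of $A_n$ and $\sigma_n$ of $B_n$ on a common Hilbert space such that the ultraproduct representations satisfy $\sigma\circ\Theta=\pi$.
\end{defin}

The Kadison--Kastler distance between two algebras on the same Hilbert space is the Hausdorff distance between their unit balls. Faithful representations $\pi_n$ and $\sigma_n$ define a trivial isomorphism exactly when the distance between $\pi_n(A_n)$ and $\sigma_n(B_n)$ tends to $0$ along $U$. A trivial isomorphism clearly has product form.

The rest of this section collects the known results that will be used. The first is standard. Its two parts will be called {\em saturation} and {\em selection}.

\begin{lemma}
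\begin{enumerate}
\item A countable family of $\Pi$-sets with the finite intersection property has nonempty intersection. Hence projections of $\Pi$-sets are $\Pi$-sets, and $\Sigma$-conditions are closed under universal quantification over a $\Pi$-set.
\item If $P$ is a $\Sigma$-set of pairs then there is an internal map $f$ such that $(s,f(s))\in P$ whenever $(s,s')\in P$ for some $s'$.
\end{enumerate}
\end{lemma}

For the second part write $P=\bigcup_j P^j$ and choose $f_n(s)$ so that $(s,f_n(s))\in P^j_n$ with $j$ as small as possible.

Kaplansky's density theorem and Kadison's transitivity theorem \cite{ped} will be used freely. A pure state $\chi$ of $A$ is supported by a minimal projection $s(\chi)\in A^{**}$. If $\psi$ is another pure state then
\begin{equation}\label{trans}
\|\psi-\chi\|^2=4\bigl(1-\psi(s(\chi))\bigr).
\end{equation}
Here $\psi(s(\chi))=|\langle\xi,\zeta\rangle|^2$ if the states are given by unit vectors $\xi,\zeta$ of one irreducible representation, and $\psi(s(\chi))=0$ if their representations are inequivalent.

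\begin{lemma}\label{excise}
(Akemann, Anderson and Pedersen \cite{aap}) If $\beta$ is a pure state of a separable unital C*-algebra then there are positive contractions $e_k$ such that $\beta(e_k)=1$, $e_ke_l=e_l$ for $k<l$, and $\|e_k(y-\beta(y))e_k\|\to0$ for every $y$. In particular $\|ye_k\|$ decreases to $\beta(y^*y)^{1/2}$.
\end{lemma}

The elements $1-e_k$ are an approximate unit for $L\cap L^*$, where $L$ is the left kernel of $\beta$, obtained by functional calculus from a strictly positive element.

\begin{lemma}\label{ulam}
(McKenney and Vignati \cite{mv.ulam}) For each $\eps>0$ there is $\delta>0$ with the following property. Let $\alpha$ map a finite dimensional C*-algebra into any C*-algebra, sending contractions to contractions. Suppose that it preserves sums, products, adjoints and scalar multiples to within $\delta$, for contractions and scalars of modulus at most $1$. Then $\alpha$ is within $\eps$ of a $*$-homomorphism on the unit ball.
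\end{lemma}

\begin{lemma}\label{close}
(Christensen, Sinclair, Smith, White and Winter \cite{cssww}) There is $\delta>0$ such that any C*-algebra within Kadison--Kastler distance $\delta$ of a separable nuclear C*-algebra is isomorphic to it.
\end{lemma}

\section{The proof}

The ultrafilter will be constructed first, without reference to C*-algebras. Let $X=\omega^\omega$. A subset of $\omega\times\omega$ codes, by its vertical sections, an internal subset of $X$, and the two will often be identified. A {\em model} is a countable elementary submodel of a sufficiently large $H(\kappa)$. An internal object belongs to a model if a sequence inducing it does. If $I$ is an ideal then a family of sets is {\em $I$-positive} if none of its finite intersections is in $I$.

\begin{defin}
Let $\Omega$ be $\omega$ or $\omega\times\omega$, and for $z\in\Omega$ let $n(z)$ be $z$ or its first coordinate respectively. A {\em relation on $\Omega$} is a set $R\subseteq\Omega\times\omega^r$. For $b^1,\dots,b^r\in X$ let
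$$R(b^1,\dots,b^r)=\{z\in\Omega:(z,b^1(n(z)),\dots,b^r(n(z)))\in R\}.$$
If $I$ is an ideal on $\Omega$ then a sequence $\bar b=\langle b^k:k\in\omega\rangle$ from $X$ is {\em $I$-indiscernible for $R$} if the truth of $R(b^{k_1},\dots,b^{k_r})\in I$ is the same for all $k_1<\dots<k_r$.

Given a finite set $\cN_0$ of relations and $m\in\omega$, consider the set of $z\in\Omega$ such that, for each $R\in\cN_0$, the truth of $z\in R(b^{k_1},\dots,b^{k_r})$ is the same for all $k_1<\dots<k_r<m$. The family of these sets, for $\cN_0\subseteq\cN$ and $m\in\omega$, is denoted by $\Hom(\bar b,\cN)$.
\end{defin}

\begin{lemma}\label{ramsey}
Let $N$ be a model and let $\bar b$ be $I$-indiscernible for all relations on $\Omega$ in $N$. If $C\in N$ is a subset of $\Omega$ and $C\notin I$ then $\{C\}\cup\Hom(\bar b,N)$ is $I$-positive.
\end{lemma}
\proof
The family $\Hom(\bar b,N)$ is directed, so it suffices to consider one member, given by $\cN_0$ and $m$. Its intersection with $C$ is $R(b^0,\dots,b^{m-1})$, where $R\in N$ is the relation which says that $z\in C$ and that the $m$-tuple is homogeneous at $z$ for $\cN_0$. By the finite Ramsey theorem there is $l$ such that $C$ is the union of the sets $R(b^{k_0},\dots,b^{k_{m-1}})$ with $k_0<\dots<k_{m-1}<l$. One of these is not in $I$ and so, by indiscernibility, none is.
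\stopproof

Note that $I$ is not required to belong to $N$.

\begin{defin}
A {\em cylinder system} consists of analytic families $\cC^m_n$ of nonempty subsets of $\omega$, for $m\geq1$ and $n\in\omega$, such that $\omega\in\cC^1_n$ and every nonempty intersection of a member of $\cC^m_n$ with a member of $\cC^r_n$ is in $\cC^{m+r}_n$. A {\em cylinder of rank $m$} is an internal set $Q\subseteq X$ with $Q_n\in\cC^m_n$ for almost all $n$. An internal set is {\em dense in $Q$} if it meets every cylinder contained in $Q$, and it is {\em nowhere dense} if it is dense in no cylinder.
\end{defin}

The codes of nowhere dense sets form a proper ideal $I$ on $\omega\times\omega$. By saturation, $C\notin I$ if and only if there is $m$ such that for every $r$
\begin{equation}\label{nwd}
\{n:(\exists Q\in\cC^m_n)(\forall Q'\in\cC^r_n)(Q'\subseteq Q\rightarrow Q'\cap C_n\neq\emptyset)\}\in U.
\end{equation}
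The condition on $C_n$ in (\ref{nwd}) is $\mathbf\Sigma^1_2$ and hence absolute for forcing extensions.

\begin{defin}
Fix a cylinder system with nowhere dense ideal $I$. Suppose that $\lambda$ assigns to each $b\in X$ a sequence of functions $\lambda^b_n:\omega\to[-2,2]$, and let
$$\Delta(b,b',\eta)=\{(n,m):|\lambda^b_n(m)-\lambda^{b'}_n(m)|>\eta\}.$$
Then $\lambda$ is {\em tame} if there are a decreasing sequence of sets $C_j\notin I$ and a countable family $\cN$ of relations on $\omega\times\omega$ such that
$$\{C_j:j\in\omega\}\cup\Hom(\bar b,\cN)\cup\{\Delta(b^0,b^1,\eta)\}$$
fails to be $I$-positive for every $\bar b$ and every $\eta>0$.

A function $\Lambda:X\times X\to[-2,2]$ is {\em separately internal} if all of the functions $\Lambda(b,\cdot)$ and $\Lambda(\cdot,x)$ are internal. It is tame if $\lambda$ is, where $\lambda^b$ is a sequence inducing $\Lambda(b,\cdot)$. The ultrafilter $U$ is {\em taming} if every separately internal function is tame for every cylinder system.
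\end{defin}

The choice of the sequences $\lambda^b$ is immaterial because $\eta$ is arbitrary. The next notion takes the place of an oracle.

\begin{defin}
A {\em promise} is a family $\langle\bar b_i:i\in S\rangle$ of sequences from $X$ indexed by a stationary set $S\subseteq\omega_1$. An ideal $I$ on $\Omega$ {\em respects} it if, for every relation $R$ on $\Omega$, the set of $i\in S$ such that $\bar b_i$ is not $I$-indiscernible for $R$ is nonstationary. An ultrafilter respects a promise if its dual ideal does.
\end{defin}

By (\ref{nwd}), whether $R(b^1,\dots,b^r)$ is nowhere dense is decided by the values under $U$ of countably many relations on $\omega$. Hence a nowhere dense ideal respects every promise that $U$ respects. Subsets of $\omega_1$ will be called almost disjoint if their intersection is countable.

\begin{lemma}\label{extend}
Assume $2^{\aleph_0}=\aleph_1$. Let $I$ be a proper ideal on $\Omega$ respecting a family $\cK$ of at most $\aleph_1$ promises with almost disjoint domains.
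\begin{enumerate}
\item There is an ultrafilter $p$ on $\Omega$ which is disjoint from $I$ and respects $\cK$.
\item Suppose also that $I$ is a nowhere dense ideal, that $\lambda$ is not tame, and that $S$ is stationary and almost disjoint from the domains of the members of $\cK$. Then $p$ can be chosen to respect a further promise $\langle\bar b_i:i\in S'\rangle$, with $S'\subseteq S$, such that for each $i\in S'$ there is $\eta>0$ with $\Delta(b^0_i,b^1_i,\eta)\in p$.
\end{enumerate}
\end{lemma}
\proof
For the first part let $S=\emptyset$. Construct continuous increasing sequences of models $N_i$ and of ultrafilters $p_i$ of the algebras $\mathcal P(\Omega)\cap N_i$, for $i\in\omega_1$, with each $p_i$ disjoint from $I$. Arrange that $I,\cK,S\in N_0$ and that every relation and every member of $\cK$ is eventually in $N_i$. At step $i$ a countable $I$-positive family containing $p_i$ is chosen, its members are put into $N_{i+1}$, and it is extended to $p_{i+1}$. The family is $p_i$ itself unless $N_i\cap\omega_1=i$ and one of the following cases occurs.
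\begin{itemize}
\item The ordinal $i$ is in the domain of a promise in $\cK\cap N_i$, whose $i$th term is $\bar b$. Since $i$ lies in every closed unbounded set in $N_i$, the sequence $\bar b$ is $I$-indiscernible for all relations in $N_i$. Use $p_i\cup\Hom(\bar b,N_i)$, which is positive by Lemma~\ref{ramsey}.
\item The ordinal $i$ is in $S$. As $\lambda$ is not tame, there are $\bar b_i$ and $\eta$ such that $p_i\cup\Hom(\bar b_i,N_i)\cup\{\Delta(b_i^0,b_i^1,\eta)\}$ is positive. Use this family.
\end{itemize}
At most one instruction applies, because the intersection of two almost disjoint sets in $N_i$ is contained in $i$. Let $p=\bigcup_ip_i$ and $S'=\{i\in S:N_i\cap\omega_1=i\}$. If $\Hom(\bar b,N_i)\subseteq p$ then $\bar b$ is indiscernible, with respect to the dual ideal of $p$, for every relation in $N_i$. So $p$ respects all of the promises.
\stopproof

The proof of the next lemma uses the approximations from Lemma~2.3 of \cite{shst}.

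\begin{lemma}\label{cohen}
In $V$ let $p$ be an ultrafilter on $\omega\times\omega$ whose first projection is nonprincipal. Let $V[G]$ be obtained by adding any number of Cohen reals, one of which is $c\in\omega^\omega$. In $V[G]$ let $J$ be the ideal of those subsets of $\omega$ which are disjoint from $\{n:(n,c(n))\in C\}$ for some $C\in p$. Then $J$ is proper and respects every promise that $p$ respects in $V$.
\end{lemma}
\proof
Every $C\in p$ has infinitely many nonempty sections, so $J$ is proper by genericity. Let $R\in V[G]$ be a relation on $\omega$. Choose a countable set of Cohen coordinates which adds both $R$ and $c$, and consider only conditions on these coordinates. For each such condition $q$ define, in $V$, a relation on $\omega\times\omega$ by
$$R^q=\{((n,m),\bar t):\mbox{some extension of $q$ forces $\dot c(n)=m$ and $(n,\bar t)\in\dot R$}\}.$$
Let $\vec b$ be a finite tuple from $X\cap V$. If $q\in G$ and $n\in R(\vec b)$ then $(n,c(n))\in R^q(\vec b)$. So $R^q(\vec b)\notin p$ implies that $R(\vec b)\in J$. Conversely, if $q\in G$ forces that $C\in p$ witnesses $R(\vec b)\in J$ then $R^q(\vec b)\cap C=\emptyset$. Hence $R(\vec b)\in J$ if and only if $R^q(\vec b)\notin p$ for some $q\in G$. A sequence in $V$ which is indiscernible with respect to $p$ for the countably many relations $R^q$ is therefore $J$-indiscernible for $R$.
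\stopproof

\begin{theor}\label{taming}
Suppose that $V$ satisfies $\lozenge_{\omega_1}$ and $\lozenge(\{\delta\in\omega_2:\mathrm{cf}(\delta)=\omega_1\})$. Then there is a taming ultrafilter after $\aleph_2$ Cohen reals are added to $V$.
\end{theor}
\proof
Let $\{c_\alpha:\alpha\in\omega_2\}$ be the Cohen reals, let $V_\alpha$ be the extension by the first $\alpha$ of them, and let $V[G]$ be the final model. For $\alpha\in\omega_2$ the Continuum Hypothesis holds in $V_\alpha$. Use $\lozenge_{\omega_1}$ to choose almost disjoint stationary sets $\{S_\alpha:\alpha\in\omega_2\}$ in $V$. Stationary sets are preserved throughout by the countable chain condition. By a recursion on names, carried out in $V$, the following objects of $V_\alpha$ will be chosen:
\begin{itemize}
\item a nonprincipal ultrafilter $U_\alpha$ on $\omega$ respecting the promises made before stage $\alpha$;
\item at most one new promise, with domain contained in $S_\alpha$;
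\item an ultrafilter $p_\alpha$ on $\omega\times\omega$ which projects onto $U_\alpha$ and respects all of these promises.
\end{itemize}
It is required that $\{n:(n,c_\alpha(n))\in C\}\in U_\beta$ whenever $\alpha<\beta$ and $C\in p_\alpha$. In particular the $U_\alpha$ increase.

The ultrafilter $U_0$ is arbitrary. Suppose that $\beta$ is a successor or has cofinality $\omega$. For $\alpha<\beta$ let $J_\alpha\in V_\beta$ be the ideal obtained from $p_\alpha$ and $c_\alpha$ by Lemma~\ref{cohen}. These ideals increase with $\alpha$. Given an earlier promise, their union is the union of countably many of them which respect it, and so it also respects it. The first part of Lemma~\ref{extend} now yields $U_\beta$. If $\beta\leq\omega_2$ has uncountable cofinality let $U_\beta=\bigcup_{\alpha<\beta}U_\alpha$. This is an ultrafilter respecting the earlier promises because no new reals appear at $\beta$.

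To choose $p_\delta$, fix in $V$ a list $\{\dot r_\xi:\xi\in\omega_2\}$ of the nice names for reals. A name for a function from reals to reals is described by some $g:\omega_2\to\omega_2$ in $V$, the value at $\dot r_\xi$ being $\dot r_{g(\xi)}$. For all $\delta$ of cofinality $\omega_1$ in a closed unbounded set, the first $\delta$ names are exactly those using only coordinates below $\delta$, and $g\restriction\delta$ describes the restriction of the function to $V_\delta$. Use the second diamond sequence to guess $g\restriction\delta$ together with the index of a code for a cylinder system. Suppose that the guess describes a cylinder system and an assignment $\lambda$ which is not tame in $V_\delta$ with respect to $U_\delta$. Then obtain $p_\delta$ and a new promise from the second part of Lemma~\ref{extend}, with $S=S_\delta$. This $p_\delta$ projects onto $U_\delta$ since $Y\times\omega$ is nowhere dense for $Y\notin U_\delta$. At all other stages make no promise and let $p_\delta=\{C:\{n:(n,0)\in C\}\in U_\delta\}$.

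Let $U=U_{\omega_2}$ and suppose that some separately internal $\Lambda$, given by $\lambda$, is not tame in $V[G]$. This means that for each real coding $\{C_j:j\in\omega\}$ and $\cN$ there is a real coding a counterexample $(\bar b,\eta)$. Every closed unbounded subset of $\omega_2$ in $V[G]$ contains one from $V$. Hence there is $\delta$ at which the cylinder system and $\lambda\restriction V_\delta$ are guessed correctly and the reals of $V_\delta$ are closed under a choice of counterexamples. By the absoluteness of (\ref{nwd}), $\lambda\restriction V_\delta$ is not tame in $V_\delta$. So a promise $\langle\bar b_i:i\in S'\rangle$ was made at $\delta$, and the choice of $p_\delta$ ensures that
$$\Lambda(b^0_i,c_\delta)\neq\Lambda(b^1_i,c_\delta)\quad\mbox{for all }i\in S'.$$
However $\Lambda(\cdot,c_\delta)$ is induced by some functions $t_n$. For all but nonstationarily many $i\in S'$, the sequence $\bar b_i$ is indiscernible with respect to $U$ for every relation $\{(n,m):t_n(m)<r\}$ with $r$ rational. For such $i$ the two values are equal, which is a contradiction.
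\stopproof

It will next be shown that a tame function is, in a suitable sense, somewhere internal. Given a model $N$ and $x\in X$, say that tuples $\vec b$ and $\vec b'$ have the {\em same type over $(N,x)$} if $(x,\vec b)$ and $(x,\vec b')$ belong to the same internal sets in $N$. A sequence is {\em indiscernible over $(N,x)$} if its increasing tuples of each length have the same type. The following is the usual coheir argument.

\begin{lemma}\label{coheir}
If $b,b'\in X$ have the same type over $(N,x)$ then there are $b^1,b^2,\dots$ such that both $b,b^1,b^2,\dots$ and $b',b^1,b^2,\dots$ are indiscernible over $(N,x)$.
\end{lemma}
\proof
Let $M$ consist of the points $f(x)$ where $f\in N$ is an internal map from $X$ to $X$. If $R\in N$ is internal and $(x,b)\in R$ then $\{m\in M:(x,m)\in R\}$ is not empty, since $N$ contains an internal Skolem function for $R$. Let $\mathcal D$ be an ultrafilter on $M$ containing all of these sets. Use saturation to choose $b^k$ so that $(\vec a,b^k)\in R$ if and only if $\{m:(\vec a,m)\in R\}\in\mathcal D$, for all internal $R\in N$ and all tuples $\vec a$ from $M\cup\{b,b',b^1,\dots,b^{k-1}\}$. For an increasing $r$-tuple $\vec b$ from either sequence, eliminate the entries beginning with the last. This shows that $(x,\vec b)\in R$ if and only if
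$$(\forall^{\mathcal D}m_r)\cdots(\forall^{\mathcal D}m_1)\ (x,m_1,\dots,m_r)\in R,$$
which does not depend on $\vec b$.
\stopproof

\begin{defin}
A {\em test} for a cylinder system is a sequence $t$ of functions $t_n:\omega\to[-2,2]$ such that every nonempty preimage of an open interval under $t_n$ is in $\cC^1_n$. The internal function which it induces is also denoted by $t$.
\end{defin}

\begin{lemma}\label{somewhere}
Let $\Lambda$ be separately internal and tame. Suppose that to each cylinder $Q$ are assigned a $\Pi$-set $Z_Q\subseteq X$ and an internal set $T_Q$ of tests such that
\begin{itemize}
\item[\bf a.] if $b\in Z_Q$ then $\Lambda(b,\cdot)$ is induced by a member of $T_Q$;
\item[\bf b.] for each $x\in X$, each finite $T\subseteq T_Q$ and each $\eta>0$ there is $x'\in Q$ such that $|t(x')-t(x)|<\eta$ for all $t\in T$.
\end{itemize}
Then for every $\eps>0$ there are an internal function $\gamma$ and an intersection $Z$ of finitely many of the sets $Z_Q$ such that $|\gamma-\Lambda|\leq\eps$ on $Z\times X$.
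\end{lemma}
\proof
It suffices to obtain the bound $2\eps$. For a finite set $T$ of tests let $O(x,T,\eta)$ be the cylinder whose $n$th section is
$$\{m:|t_n(m)-t_n(x(n))|<\eta\mbox{ for all }t\in T\}.$$
Let $C_j$ and $\cN$ witness tameness and choose cylinders $Q_j$ such that $C_j$ is dense in $Q_j$. Let $Z^j=\bigcap_{i\leq j}Z_{Q_i}$. Let $N$ be a model containing the cylinder system, $\cN$ and the sequences of the sets $C_j$, $Z_{Q_j}$ and $T_{Q_j}$.

Fix $x\in X$. It will first be shown that, on $\bigcap_jZ^j$, the value $\Lambda(b,x)$ depends only on the type of $b$ over $(N,x)$. If not then, by Lemma~\ref{coheir}, there are $\eta>0$ and a sequence $\bar b$ from $\bigcap_jZ^j$, indiscernible over $(N,x)$, such that $|\Lambda(b^0,x)-\Lambda(b^1,x)|>3\eta$. Fix $j$. Let $J$ be the ideal of sets $C$ such that $C\cap O(x,T,\eta')$ is nowhere dense for some finite $T\subseteq T_{Q_j}$ and some rational $\eta'>0$. It contains the nowhere dense ideal $I$. By (b), each of these cylinders $O(x,T,\eta')$ meets $Q_j$, and so $C_j\notin J$. By (a), one of them is contained in $\Delta(b^0,b^1,\eta)$, and so the complement of this set is in $J$.

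Moreover, $\bar b$ is $J$-indiscernible for every relation $R\in N$. To see this let $\vec b$ and $\vec b'$ be increasing tuples from $\bar b$ of the appropriate length, and let a tuple of tests $\vec t$ and $\eta'$ witness that $R(\vec b)\in J$. The internal sets in $N$ are closed under projection. So saturation provides $\vec t'$ such that $(x,\vec b,\vec t)$ and $(x,\vec b',\vec t')$ belong to the same internal sets in $N$. By (\ref{nwd}), $\vec t'$ witnesses that $R(\vec b')\in J$. Lemma~\ref{ramsey} now shows that $\{C_j,\Delta(b^0,b^1,\eta)\}\cup\Hom(\bar b,N)$ is $J$-positive, and hence $I$-positive. Since $j$ was arbitrary this contradicts the choice of the $C_j$ and $\cN$.

Because $\Lambda(\cdot,x)$ is internal, saturation now gives $j$ and finitely many internal sets in $N$ such that membership of $(x,b)$ in these determines $\Lambda(b,x)$ to within $\eps/2$ for $b\in Z^j$. Hence there is an internal function $f\in N$, with finitely many rational values, such that $x$ belongs to
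$$Y_{f,j}=\{x'\in X:|f(b,x')-\Lambda(b,x')|<\eps\mbox{ for all }b\in Z^j\}.$$
So these countably many sets cover $X$. It follows that there are $f$, $j$ and an internal set $C\notin I$ such that $Y_{f,j}$ meets every internal subset of $C$ which is not in $I$. Otherwise a decreasing sequence of internal sets not in $I$ could be chosen to avoid each $Y_{f,j}$ in turn, contrary to saturation. Let $C$ be dense in the cylinder $Q$, of rank $m$, and let $Z=Z^j\cap Z_Q$.

For $b\in X$ and a test $t$ let $\Bad(b,t)$ be the internal set with sections
$$\{k\in C_n:|t_n(k)-f_n(b(n),k)|>\eps\}.$$
Call a set {\em thin} if every cylinder of rank $m+2$ contains a cylinder disjoint from it. The pairs $(b,t)$ such that $t\in T_Q$ and $\Bad(b,t)$ is thin form a $\Sigma$-set, since the cylinders of each fixed rank form an internal set. If $b\in Z$ and $t\in T_Q$ induces $\Lambda(b,\cdot)$ then $\Bad(b,t)$ misses $Y_{f,j}$. It is therefore nowhere dense, and hence thin. By selection there is an internal map $g$ such that $g(b)\in T_Q$ and $\Bad(b,g(b))$ is thin for all $b\in Z$. Let $\gamma(b,x)=g(b)(x)$.

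Now take $b\in Z$, $t$ as above, $x\in X$ and $\eta>0$. By (b), $Q\cap O(x,\{t,g(b)\},\eta)$ is a cylinder of rank $m+2$. It contains a cylinder missing $\Bad(b,g(b))$, and this contains one which also misses $\Bad(b,t)$. The last cylinder contains a point $x'$ of $C$. Both $t(x')$ and $g(b)(x')$ are within $\eps$ of $f(b,x')$, and so $|\Lambda(b,x)-\gamma(b,x)|\leq2\eps+2\eta$.
\stopproof

For the next four lemmas suppose that $A_n$ and $B_n$ are unital and that $\Theta:\bA\to\bB$ is an isomorphism. Nonempty countable sets will be identified with $\omega$ by means of enumerations, with repetitions allowed. Members of $X$ are compared modulo $U$.

Given pure states $\beta_n$ of $B_n$, let $\beta$ be their ultralimit and let $F=\beta\circ\Theta$. Choose $e_{n,k}$ for $\beta_n$ as in Lemma~\ref{excise}. For $k\in X$ let $e_k\in\bB$ be represented by $\langle e_{n,k(n)}:n\in\omega\rangle$ and let $E_k=\Theta^{-1}(e_k)$. Then $F(E_k)=1$ and $E_kE_l=E_l$ for $k<l$. Also, for each $a\in\bA$,
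\begin{equation}\label{exc}
E_k(a-F(a))E_k=0\quad\mbox{for all sufficiently large }k\in X.
\end{equation}

\begin{lemma}\label{criterion}
Suppose that for each $\eps>0$ there is $k\in X$ such that the map $l\mapsto E_l$ is within $\eps$ of an internal map on $\{l:l\geq k\}$. Then $F$ is an ultralimit of pure states of the $A_n$.
\end{lemma}
\proof
Fix $\eps$ and let the internal map be given by elements $y_{n,l}\in A_n$. Since each $E_l$ is positive and of norm one, the same may be assumed of the $y_{n,l}$. For almost all $n$,
$$\|(1-y_{n,l})y_{n,m}\|\leq3\eps\quad\mbox{whenever }k(n)\leq l<m.$$
Fix such an $n$, choose states $\varphi_m$ with $\varphi_m(y_{n,m})=1$, and let $\varphi$ be a weak$^*$ cluster point of them. Then $\varphi(y_{n,l})\geq1-3\eps$ for all $l\geq k(n)$. By Choquet's theorem $\varphi$ is the barycentre of a probability measure on the pure states. By Fatou's lemma there is a pure state $\psi_n$ such that $\psi_n(y_{n,l})>1-4\eps$ for infinitely many $l$.

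Let $\psi=\lim_U\psi_n$. There are arbitrarily large $l\in X$ with $\psi(1-E_l)\leq5\eps$. If $a$ is a contraction then (\ref{exc}) and the Cauchy--Schwarz inequality give $|\psi(a)-F(a)|\leq4\sqrt{5\eps}$. The ultralimits of pure states form a metric ultraproduct, and hence a norm closed set, so $F$ is one of them.
\stopproof

\begin{lemma}\label{pure}
If $U$ is taming then $F$ is an ultralimit of pure states of the $A_n$.
\end{lemma}
\proof
Choose countable dense subsets of the unit balls of the $A_n$, each containing a dense set of positive contractions. Identify their product with $X$, and do not distinguish its members from the contractions of $\bA$ which they represent. Let $\nu(a)=F(a^*a)^{1/2}$. The first step is to show that $\{a:\nu(a)\leq r\}$ is a $\Pi$-set for each $r\geq0$.

Use the cylinder system in which every $\cC^m_n$ consists of the cofinite sets. The nowhere dense sets are then the bounded internal sets. The function
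$$\Lambda(a,k)=\|aE_k\|=\|\Theta(a)e_k\|$$
is separately internal. It is at least $\nu(a)$, with equality for all sufficiently large $k$. Let $N$ be a model containing witnesses to its tameness, and take types over $(N,0)$. An indiscernible sequence $\bar a$ is $I$-indiscernible for all relations in $N$, by (\ref{nwd}). If $\nu(a^0)\neq\nu(a^1)$ then the complement of some $\Delta(a^0,a^1,\eta)$ is bounded, and Lemma~\ref{ramsey} contradicts tameness. So, by Lemma~\ref{coheir}, $\nu(a)$ depends only on the type of $a$.

Suppose that $a$ belongs to every internal set in $N$ which contains $\{\nu\leq r\}$. Let $\{D_j:j\in\omega\}$ be a decreasing base for the internal sets in $N$ containing $a$. Each $D_j$ contains some $a_j$ with $\nu(a_j)\leq r$. Countable subsets of $X$ are bounded, so there is $k$ such that $\|a_jE_k\|\leq r$ for all $j$. By saturation there is $a'\in\bigcap_jD_j$ with $\|a'E_k\|\leq r$. Then $\nu(a)=\nu(a')\leq r$, and this completes the first step. In particular, for each $k\in X$,
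$$L_k=\{a:\nu(a)=0\mbox{ and }a(1-E_k)=0\}$$
is a $\Pi$-set. These sets decrease as $k$ increases.

For the second step give the finite subsets of $\omega$ the product topology, and use the cylinder system in which every $\cC^m_n$ consists of the nonempty open sets. Put $e_{n,-1}=1$ and, for finite $s$, let
$$z_{n,s}=1-\sum_{j\in s}(e_{n,j-1}-e_{n,j}).$$
Thus $z_{n,[0,l]}=e_{n,l}$. A sequence $s$ of finite sets determines $z_s\in\bB$, and
$$\Lambda((a,a'),s)=\|\Theta(a)z_s-\Theta(a')\|=\|a\Theta^{-1}(z_s)-a'\|$$
is separately internal. Given a cylinder $Q$, choose $k\in X$ so that $Q_n$ contains all $s$ having a certain fixed intersection with $[0,k(n)]$. Let $Z_Q=L_k\times L_k$. Let $T_Q$ consist of the sequences of continuous functions whose $n$th term does not depend on $s\cap[0,k(n)]$. Condition (b) of Lemma~\ref{somewhere} is clear.

To check (a) let $a,a'\in L_k$ and represent $\Theta(a)$ and $\Theta(a')$ by contractions $y_n$ and $y'_n$. Since $\Theta(a)=\Theta(a)(1-e_l)$ for large $l$, it may be assumed that $\beta_n(y_n^*y_n)=0$. Since $\Theta(a)(1-e_k)=0$, the functions
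$$s\mapsto\|y_nz_{n,s\setminus[0,k(n)]}-y'_n\|$$
induce $\Lambda((a,a'),\cdot)$. They are continuous: if $s$ and $s'$ agree on $[0,m]$ then $\|y_n(z_{n,s}-z_{n,s'})\|\leq\|y_ne_{n,m}\|$, and this tends to $0$ as $m$ increases.

Given $\eps\in(0,1)$, Lemma~\ref{somewhere} therefore provides $k\in X$ and an internal $\gamma$ such that $\gamma(a,a',l)$ is within $\eps$ of $\|aE_l-a'\|$ for all $a,a'\in L_k$ and $l\in X$. Consider these conditions on $l$ and a positive contraction $y$:
\begin{itemize}
\item $\nu(y)>1-\eps$;
\item $\|(1-E_{k+1})y\|<\eps$;
\item $\bigl|\gamma(a,a',l)-\|ay-a'\|\bigr|<2\eps$ for all $a,a'\in L_k$.
\end{itemize}
By the first step they define a $\Sigma$-set, and $y=E_l$ satisfies them if $l\geq k+2$. Select an internal map $l\mapsto y_l$ satisfying them for all such $l$, and let $d=y_l-E_l$. For any $m\in X$ both $a=(1-E_m)E_{k+1}$ and $a'=aE_l$ belong to $L_k$. The third condition gives $\|ad\|\leq3\eps$, and then the second gives $\|(1-E_m)d\|\leq4\eps$. The first gives $|F(d)|\leq2\eps$ and so, by (\ref{exc}), $\|E_mdE_m\|\leq2\eps$ for large $m$. Since $d$ is self-adjoint and
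$$d=(1-E_m)d+E_md(1-E_m)+E_mdE_m,$$
it follows that $\|d\|\leq10\eps$. Lemma~\ref{criterion} now applies.
\stopproof

\begin{lemma}\label{product}
If $U$ is taming then $\Theta$ has product form.
\end{lemma}
\proof
Let $\sigma_n$ be a faithful representation of $B_n$ on $K_n$ which is the sum of countably many inequivalent irreducible representations, on spaces $K_{n,j}$. Regard $\bB$ as acting on $K=\prod_UK_n$. Call the subspaces $\prod_UK_{n,j(n)}$ {\em fibres}. They are invariant, and distinct fibres are orthogonal. Enumerate a dense set of unit vectors of $\bigcup_jK_{n,j}$. Each $b\in X$ then determines a unit vector $\xi_b$ in some fibre, and all such vectors arise in this way. Let $\beta_b$ be the vector state of $\xi_b$. By Lemma~\ref{pure}, $\beta_b\circ\Theta$ is the ultralimit $\psi^b$ of pure states $\psi^b_n$.

Let $X_n$ be a countable dense set of self-adjoint contractions of $A_n$. For $x\in\prod_nX_n$ define
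$$\Lambda(b,x)=\beta_b(\Theta(x))=\psi^b(x).$$
This is separately internal. Let $\cC^m_n$ consist of the nonempty subsets of $X_n$ defined by requiring $m$ pure states to take values in prescribed open intervals. These families are analytic because the pure states form a Polish space.

Let $Q$ be a cylinder and let $q_n\in A_n^{**}$ be the join of the supports of the states defining $Q_n$. Let $T_Q$ consist of the sequences of pure states vanishing on $q_n$. If $x^0\in Q_n$ and $x\in X_n$ then $q_nx^0q_n+(1-q_n)x(1-q_n)$ is a self-adjoint contraction. It agrees with $x^0$ on the states defining $Q_n$ and with $x$ on the states vanishing on $q_n$. It is also a weak$^*$ limit of members of $X_n$, so condition (b) of Lemma~\ref{somewhere} holds.

To define $Z_Q$ write $q_n=\sum_{i<r}s(\chi^i_n)$, where the $\chi^i_n$ are pure states and $r$ is the same for almost all $n$. Let $\chi^i=\lim_U\chi^i_n$. Call $i$ {\em relevant} if $\lim_U\psi^b_n(s(\chi^i_n))>0$ for some $b$. In this case $\psi^b_n$ and $\chi^i_n$ come from the same irreducible representation for almost all $n$. So $\chi^i=\psi^b(u^*\cdot u)$ for some unitary $u\in\bA$, and hence $\chi^i=\beta_{b_i}\circ\Theta$ where $\xi_{b_i}=\Theta(u)\xi_b$. Let
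$$Z_Q=\{b:\xi_b\perp\xi_{b_i}\mbox{ for all relevant }i\}.$$
This is a $\Pi$-set. If $b\in Z_Q$ and $i$ is relevant then (\ref{trans}) gives $\|\psi^b-\chi^i\|=\|\beta_b-\beta_{b_i}\|=2$. Using (\ref{trans}) again, $\lim_U\psi^b_n(q_n)=0$. Apply $1-q_n$ to the vector defining $\psi^b_n$ and normalize. The resulting pure states form a member of $T_Q$ which induces $\psi^b$, so (a) holds as well.

Fix $\eps>0$ and let $\gamma$ and $Z$ be given by Lemma~\ref{somewhere}. Then $Z=\{b:\xi_b\perp M\}$ where $M$ is spanned by finitely many vectors, each lying in a fibre. These may be taken to be orthonormal, and to be represented by orthonormal vectors lying in the summands $K_{n,j}$. The projection $P$ onto $M^\perp$ is thus an ultralimit of projections which leave the summands invariant. Consequently $\rho(y)=\|PyP\|$ is an internal seminorm on $\bB$, and $\rho(y)=\sup_{b\in Z}|\beta_b(y)|$ for self-adjoint $y$.

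For each $x$ there is a self-adjoint contraction $y$, namely $\Theta(x)$, such that $|\beta_b(y)-\gamma(b,x)|<2\eps$ for all $b\in Z$. Any such $y$ satisfies $\rho(\Theta(x)-y)\leq3\eps$. By selection, and by passing to real and imaginary parts, there is an internal map $h$ such that
$$\rho(\Theta(x)-h(x))\leq6\eps\quad\mbox{for all contractions }x\in\bA.$$

It remains to remove $M$. Let $K_0$ be the sum of the finite dimensional fibres which are not orthogonal to $M$. It is finite dimensional and invariant. The map $\tau(x)=\Theta(x)\restriction K_0$ is internal, because its matrix coefficients are linear combinations of states $\psi^b$. The space $M\cap K_0^\perp$ lies in the sum of finitely many infinite dimensional fibres. By transitivity there is a unitary $v\in\bB$ such that $v^*$ carries this space into $M^\perp$. Splitting $K_0^\perp$ into this space and its complement shows that, for all $y\in\bB$,
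\begin{equation}\label{five}
\|y\|\leq\|y\restriction K_0\|+\sum_{w,w'\in\{1,v\}}\rho(w^*yw').
\end{equation}
For each contraction $x$, the contraction $y=\Theta(x)$ satisfies $\|y\restriction K_0-\tau(x)\|<7\eps$ and
$$\rho\bigl(w^*yw'-h(\Theta^{-1}(w)^*\,x\,\Theta^{-1}(w'))\bigr)<7\eps\quad\mbox{for }w,w'\in\{1,v\}.$$
These five inequalities define a $\Sigma$-set of pairs $(x,y)$. By (\ref{five}), an internal selection from it is within $70\eps$ of $\Theta$ on the unit ball. So $\Theta$ is a uniform limit of internal maps there.
\stopproof

The last lemma holds for every nonprincipal ultrafilter.

\begin{lemma}\label{spatial}
Suppose that $\Theta$ has product form. If $\sigma_n$ are irreducible representations of the $B_n$ then, for almost all $n$, there are irreducible representations $\pi_n$ of the $A_n$ on the same spaces such that $\sigma\circ\Theta=\pi$. Moreover, $\Theta$ is trivial.
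\end{lemma}
\proof
Let $\Theta$ be induced by maps $\theta_n$ between the unit balls. Choosing approximate preimages shows that $\Theta^{-1}$ also has product form. Let $\sigma_n$ act on $K_n$, choose unit vectors $\eta_n\in K_n$ and let $\beta_n$ be their states. The map $l\mapsto E_l$ is internal. So, by Lemma~\ref{criterion}, $\beta\circ\Theta$ is the ultralimit of pure states. Let $(\pi_n,H_n,\xi_n)$ be their GNS representations, and drop the subscripts to denote ultraproducts. Every vector in the unit ball of $H$ is $\pi(x)\xi$ for a contraction $x$ which can be chosen coordinatewise, and similarly for $K$. Hence
$$W\pi(x)\xi=\sigma(\Theta(x))\eta$$
defines a unitary $W:H\to K$ intertwining $\pi$ and $\sigma\circ\Theta$, and $W$ is induced by maps $w_n$ between the unit balls. It must be shown that the $w_n$ can be replaced by unitaries.

There are $\eps_n$ with $\lim_U\eps_n=0$ such that, for all $x$, $\zeta$ and $\zeta'$ of norm at most $1$,
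$$\|w_n(\pi_n(x)\zeta)-\sigma_n(\theta_n(x))w_n(\zeta)\|\leq\eps_n,\qquad\|w_n(\zeta)-w_n(\zeta')\|\leq\|\zeta-\zeta'\|+\eps_n.$$
A contraction $T$ on $H_n$ is the strong limit of a net $\pi_n(x_\iota)$ with $\|x_\iota\|\leq1$. Let $\alpha_n(T)$ be a weak cluster point of $\sigma_n(\theta_n(x_\iota))$. Then $\|w_n(T\zeta)-\alpha_n(T)w_n(\zeta)\|\leq2\eps_n$. For $\|T\|>1$ put $\alpha_n(T)=\|T\|\alpha_n(T/\|T\|)$. The $\alpha_n$ induce the $*$-homomorphism $T\mapsto WTW^*$ from $\prod_UB(H_n)$ to $\prod_UB(K_n)$. They therefore satisfy the hypothesis of Lemma~\ref{ulam} with errors tending to $0$ along $U$.

So for almost all $n$, and each finite dimensional $E\subseteq H_n$ containing $\xi_n$, there is a $*$-homomorphism $\alpha_E:B(E)\to B(K_n)$ within $\eps'_n$ of $\alpha_n$ on the unit ball. Here $\lim_U\eps'_n=0$ and $\eps'_n$ does not depend on $E$. Let $T_\zeta$ be the operator $\langle\cdot,\xi_n\rangle\zeta$ and define a linear contraction on $E$ by $V_E\zeta=\alpha_E(T_\zeta)w_n(\xi_n)$. It is within $\eps_n'+2\eps_n$ of $w_n$ on the unit ball of $E$. A weak cluster point $V_n$, as $E$ increases, satisfies the same estimate on the unit ball of $H_n$. The linear operators $V_n$ induce the unitary $W$. Hence their polar parts $W_n$ are unitary for almost all $n$ and also induce $W$. The representations $W_n\pi_n(\cdot)W_n^*$ prove the first assertion.

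For the second let $\sigma_n=\bigoplus_j\sigma_{n,j}$ be a faithful sum of irreducible representations. Let $\delta_{n,j}$ be the infimum, over representations $\pi'$ of $A_n$ on the space of $\sigma_{n,j}$, of the uniform distance between $\pi'$ and $\sigma_{n,j}\circ\theta_n$ on the unit ball. By the first assertion $\lim_U\delta_{n,j(n)}=0$ for every choice of $j(n)$, and so $\lim_U\sup_j\delta_{n,j}=0$. Direct sums now give representations $\pi_n$ with $\pi=\sigma\circ\Theta$. Almost all of them are faithful because $\pi$ is isometric.
\stopproof

\begin{theor}\label{main}
It is consistent, relative to ZFC, that $2^{\aleph_0}=\aleph_2$ and there is a nonprincipal ultrafilter $U$ on $\omega$ such that every isomorphism between $U$-ultraproducts of separable C*-algebras is trivial. For this ultrafilter:
\begin{enumerate}
\item if the $A_n$ are nuclear and $\prod_UA_n\cong\prod_UB_n$ then $A_n\cong B_n$ for almost all $n$;
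\item every automorphism of a norm ultraproduct $\prod_UM_{k_n}(\mathbb C)$ is inner.
\end{enumerate}
\end{theor}
\proof
Add $\aleph_2$ Cohen reals to $L$ and let $U$ be given by Theorem~\ref{taming}. Adjoining a new unit commutes with ultraproducts, and an isomorphism is trivial if its unital extension is. So it suffices to consider unital algebras, and for these Lemmas~\ref{product} and~\ref{spatial} give triviality. The first consequence follows from Lemma~\ref{close}. For the second apply Lemma~\ref{spatial} to the identity representations, and recall that an irreducible representation of $M_k(\mathbb C)$ on $\mathbb C^k$ is conjugation by a unitary.
\stopproof

\section{Remarks and Open Questions}

Theorem~\ref{main} yields the following answer, in ZFC, to Shelah's problem for separable C*-algebras. The algebras $A$ and $B$ have isomorphic ultrapowers, for every nonprincipal ultrafilter on $\omega$ in every forcing extension, if and only if they have faithful representations at arbitrarily small Kadison--Kastler distance. (In an extension the algebras are replaced by their completions.) Indeed, such representations define a trivial isomorphism for any ultrafilter. Conversely, the hypotheses of Theorem~\ref{taming} can be forced over any model, so the representations exist in some extension. They can be taken on a separable space, so their existence is a $\Sigma^1_1$ statement about codes for $A$ and $B$ and is absolute.

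The notion of triviality can not be strengthened to require an ultraproduct of isomorphisms, even for nuclear algebras. Johnson \cite{johnson} found arbitrarily close copies of $C([0,1])\otimes K(\ell_2)$ between which no isomorphism is uniformly close to the identity.

Lemmas~\ref{spatial} and~\ref{close} have a consequence which involves no additional axioms. There is $\delta>0$ such that separable C*-algebras, one of them nuclear, are isomorphic whenever some map between their unit balls is isometric, surjective and a $*$-homomorphism to within $\delta$. The reason is that a sequence of counterexamples would induce an isomorphism of product form. Stability results for particular classes of nuclear algebras can be found in \cite{aft}.

Cohen reals entered the construction through Lemma~\ref{cohen}, and it is not clear what could replace them.

\begin{quest}
Does Martin's Axiom with $2^{\aleph_0}>\aleph_1$ imply that there is an ultrafilter as in Theorem~\ref{main}? Does $2^{\aleph_0}>\aleph_1$ alone?
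\end{quest}

The argument also depends on ultralimits of pure states, which do not pass to tracial ultraproducts of matrix algebras.

\begin{quest}
Is it consistent that, for some $U$, the tracial ultraproduct of the algebras $M_n(\mathbb C)$ has only inner automorphisms?
\end{quest}

\end{document}
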